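# SHARP BOURGAIN–BREZIS APPROXIMATION AND HODGE SYSTEMS IN CRITICAL BESOV AND TRIEBEL–LIZORKIN SPACES

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\alpha p=d$ and $1<p,q<\infty$. Bousquet, Russ, Wang and Yung proved that a function in $\dot F^{\alpha,p}_q(\mathbb R^d)$ can be approximated in $\kappa$ directions by a bounded function whenever $\kappa<\min(p,d)$. They asked whether $\kappa<d$ suffices, both for this result and for its application to Hodge systems. We show that the approximation holds if and only if $\kappa\le p$ and $\kappa<d$. By contrast, Hodge systems have bounded solutions in every degree $1\le l\le d-1$ and in every critical Besov or Triebel–Lizorkin space with $0<p<\infty$ and $0<q\le\infty$. More generally, every field in such a space is bounded modulo the range of any homogeneous differential operator with cocanceling adjoint. On a Lipschitz domain, bounded boundary values can be preserved. All these results come from one explicit construction.

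**Keywords:** Hodge systems, Bourgain–Brezis approximation, Besov spaces, Triebel–Lizorkin spaces, cocanceling operators.

## Contents

1. Introduction
2. Preliminaries
3. The approximation of $f$
4. Properties of $\omega_k$
5. Estimating $F$
6. Estimating $f-F$
7. Completion of the proof of Theorem 1.1
8. Solving Hodge systems

## 1. Introduction

### 1.1. The main results

Although $\dot W^{1,d}(\mathbb R^d)$ contains unbounded functions when $d\ge2$, Bourgain and Brezis [4, 5] discovered that its elements can be approximated in $d-1$ directions by bounded functions, with uniform estimates. They deduced that for each $l$-form $\varphi\in\dot W^{1,d}$, $1\le l\le d-1$, the system $\mathrm d\psi=\mathrm d\varphi$ has a solution in $\dot W^{1,d}\cap L^\infty$.

Bousquet, Russ, Wang and Yung [7], following [6], extended the approximation theorem to $\dot F^{d/p,p}_q$, $1<p,q<\infty$, for $\kappa<\min(p,d)$ directions. This solves the Hodge system when $l>d-p$. Their Open Problem 1.3 asks whether the condition $\kappa<p$ can be dropped from both results.

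For Hodge systems, further cases have been reached by duality. Maz'ya [12] had treated $p=q=2$, $l=1$. Arsénio obtained all degrees for a sequence of exponents $p\to1$ in [1]. In [2] he covered $\dot B^{d/p,p}_q$ for $1\le q\le p\le2$ and $\dot F^{d/p,p}_q$ for $1<p\le q\le2$. Dai, Deng, Shi, Wu and Yang [9] obtained all degrees in $\dot F^{d/p,p}_2$, $1<p<\infty$. Both [2] and [9] draw on Stolyarov's work [15]. Curcă [8] studied the divergence equation in real interpolation spaces. To our knowledge, the range of the approximation theorem itself has not been improved since [7].

Our first result determines that range exactly. Throughout the paper, $\alpha=d/p$, the letter $A$ stands for $B$ or $F$, and $[\![a,b]\!]=[a,b]\cap\mathbb Z$. We write $x=(x',x'')\in\mathbb R^\kappa\times\mathbb R^{d-\kappa}$.

**Theorem 1.1.** *Let $1<p<\infty$. Let $0<q\le\infty$ if $A=F$, and $1<q\le\infty$ if $A=B$. For $\kappa\in[\![1,d]\!]$ and an integer $m\ge1$, the following are equivalent.*

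*(i) For every $\delta>0$ there is $C_\delta$ such that each $f\in\dot A^{\alpha,p}_q(\mathbb R^d)$ admits $F\in\dot A^{\alpha,p}_q\cap L^\infty$ with*
$$\sum_{|\gamma|=m}\|\partial_{x'}^\gamma(f-F)\|_{\dot A^{\alpha-m,p}_q}\le\delta\|f\|_{\dot A^{\alpha,p}_q},\qquad \|F\|_{L^\infty}+\|F\|_{\dot A^{\alpha,p}_q}\le C_\delta\|f\|_{\dot A^{\alpha,p}_q}.$$

*(ii) $\kappa\le mp$ and $\kappa<d$.*

For $m=1$, this adds the endpoint $\kappa=p$ to [7, Theorem 1.1] and shows that no further direction can be added. For example, the optimal number of directions in $\dot W^{2,d/2}(\mathbb R^d)$, $d\ge3$, is the integer part of $d/2$.

The obstruction in Theorem 1.1 does not affect differential systems. Let $U,V$ be finite-dimensional Euclidean spaces, and let $P(D)=\sum_{|\gamma|=m}P_\gamma\partial^\gamma$ with linear maps $P_\gamma:U\to V$. We assume that
$$\operatorname{span}\bigcup_{\xi\in\mathbb R^d}P(\xi)U=V.\tag{1.1}$$
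In the terminology of Van Schaftingen [17], the adjoint of $P(D)$ is cocanceling. No condition is placed on the rank of $P(\xi)$.

**Theorem 1.2.** *Let $0<p<\infty$ and $0<q\le\infty$, and assume (1.1). Every $f\in\dot A^{\alpha,p}_q(\mathbb R^d;V)$ can be written as $f=F+P(D)u$ with*
$$\|F\|_{L^\infty}+\|F\|_{\dot A^{\alpha,p}_q}+\|u\|_{\dot A^{\alpha+m,p}_q}\lesssim\|f\|_{\dot A^{\alpha,p}_q}.$$
*If $q<\infty$, one can take $F$ continuous and vanishing at infinity.*

Condition (1.1) is necessary unless $\dot A^{\alpha,p}_q$ already embeds into $L^\infty$. To see this, take the scalar product with a vector orthogonal to all the ranges $P(\xi)U$.

**Corollary 1.3.** *Let $0<p<\infty$, $0<q\le\infty$ and $l\in[\![1,d-1]\!]$. For every $l$-form $\varphi\in\dot A^{\alpha,p}_q$ there is an $l$-form $\psi$ such that*
$$\mathrm d\psi=\mathrm d\varphi,\qquad\|\psi\|_{L^\infty}+\|\psi\|_{\dot A^{\alpha,p}_q}\lesssim\|\mathrm d\varphi\|_{\dot A^{\alpha-1,p}_q}.$$

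This removes all the restrictions on $p,q,l$ in [1, 2, 7, 9]. Those works leave open, for instance, the spaces $\dot B^{d/p,p}_p$ with $2<p\le d-l$. The assumption $p<\infty$ is necessary (Remark 8.2).

Our last result concerns bounded domains, the subject of [7, Open Problem 1.5]. Undotted letters denote inhomogeneous spaces. The definition of the trace is recalled in Section 8.

**Theorem 1.4.** *Let $d\ge2$ and let $\Omega\subset\mathbb R^d$ be a bounded Lipschitz domain. Let $p,q,P(D)$ be as in Theorem 1.2, and let $f\in A^{\alpha,p}_q(\mathbb R^d;V)$ satisfy $\operatorname{tr}f\in L^\infty(\partial\Omega)$. There is $u$, supported in $\overline\Omega$, with $\|u\|_{A^{\alpha+m,p}_q}\lesssim\|f\|_{A^{\alpha,p}_q}$, such that $F=f-P(D)u$ satisfies*
$$\operatorname{tr}F=\operatorname{tr}f,\qquad\|F\|_{L^\infty(\Omega)}\lesssim\|f\|_{A^{\alpha,p}_q}+\|\operatorname{tr}f\|_{L^\infty(\partial\Omega)}.$$

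In particular, an $l$-form $\varphi\in A^{\alpha,p}_q(\Omega)$, $l\ge1$, with zero trace has the same differential as a bounded form in $A^{\alpha,p}_q(\Omega)$ with zero trace.

### 1.2. An overview of the strategy

In [5] and [7], the Littlewood–Paley pieces of $f$ are added one at a time. At each step the current sum is multiplied by a factor of the form $1-\omega_k$, where $\omega_k$ majorizes the new piece. Positivity of $\omega_k$ keeps the sum bounded, but leaves little control over the form of the error.

We keep the idea of damping, but we only subtract translates and dilates of one matrix-valued profile $\Psi$ with $\Psi(0)=\mathrm{Id}$:
$$F_k=F_{k-1}+\Delta_kf-\sum_{z\in Z_k}\omega_k(z)\,\Psi(2^k(\cdot-z))\,F_{k-1}(z).$$
If $\Psi$ lies in the range of $P(D)$, so does the whole correction. However, $\Psi$ then has mean zero. It damps near the centers $z$ and may amplify elsewhere.

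To overcome this, we build majorants $\omega_k(x)$ that are almost nonincreasing in $k$. Most of $\sum_k\omega_k(x)$ then comes from *flat* scales, around which $k\mapsto\omega_k(x)$ is nearly constant. The key observation (Lemma 4.3) is that two points which are flat at scale $2^{-k}$ are either much closer than $2^{-k}$ or much farther apart. We put one center in each cluster of flat points. Damping then occurs at every flat scale, and it outweighs the errors made at the other scales.

The resulting bound on the coefficients does not depend on $\Psi$. This is what gives the endpoint $\kappa=mp$, where the only available gain is that of a logarithmic cut-off.

Several ingredients have earlier sources. The selection of dominant frequencies in (3.1) is a variant of the splitting in [5]. Majorants given by discrete $\ell^p$ convolutions appear in [18, 7]. Our use of flat scales is inspired by the flat and convex atoms of Ayoush, Stolyarov and Wojciechowski [3] and of Stolyarov [14], where near equality in a monotonicity formula forces concentration near a point.

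We do not treat the Heisenberg group, the subject of [7, Open Problem 1.4]. Our method also leaves the following question open.

**Open problem 1.5.** *What is the optimal growth of $C_\delta$ in Theorem 1.1 as $\delta\to0$?*

Section 2 collects standard facts. The construction is set up in Section 3 and analyzed in Sections 4 and 5. Sections 6 and 7 contain the proof of Theorem 1.1, and Section 8 the proofs of the other results. We write $a\lesssim b$ when $a\le Cb$ with $C$ depending only on $d,p,q,m,P,\Omega$. Any further dependence is indicated. The open ball of center $z$ and radius $R$ is $B(z,R)$, and $B_R=B(0,R)$.

## 2. Preliminaries

Let $\Delta_j$ be the Fourier multiplier with symbol $\phi(2^{-j}\xi)$. Here $\phi$ is smooth, real, radial and supported in $\{1/2\le|\xi|\le2\}$, and $\sum_j\phi(2^{-j}\xi)=1$ for $\xi\ne0$. For a sequence of functions $(g_j)$, set
$$[g_j]_{B,q}=\big\|\,\|2^{\alpha j}g_j\|_{L^p}\big\|_{\ell^q(j)},\qquad[g_j]_{F,q}=\big\|\,\|2^{\alpha j}g_j\|_{\ell^q(j)}\big\|_{L^p}.$$
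As in [7], homogeneous spaces are subspaces of $\mathcal Z'$, the tempered distributions modulo polynomials. They are defined by
$$\|f\|_{\dot A^{\alpha+s,p}_q}=[2^{sj}\Delta_jf]_{A,q}.$$

Let $\mathcal D_j$ be the family of half-open dyadic cubes of side $2^{-j}$, and let $x_Q$ be the center of $Q$. To a sequence of $C^1$ functions $f_j$ we attach
$$c_Q=\sup_Q\big(|f_j|+2^{-j}|\nabla f_j|\big)\quad(Q\in\mathcal D_j),\qquad c_j=\sum_{Q\in\mathcal D_j}c_Q\mathbf 1_Q.\tag{2.1}$$

**Proposition 2.1.** *Let $0<p<\infty$, $0<q\le\infty$ and $s\in\mathbb R$.*

1. *If $f_j=\Delta_jf$, then $[c_j]_{A,q}\lesssim\|f\|_{\dot A^{\alpha,p}_q}$.*
2. *If $g_k$ has spectrum in $\{2^{k-1}\le|\xi|\le2^{k+1}\}$, then $\|\sum_kg_k\|_{\dot A^{\alpha+s,p}_q}\le C_s[2^{sk}g_k]_{A,q}$.*
3. *There is an integer $m_0=m_0(d,p,q,s)$ with the following property. Suppose that, for $Q\in\mathcal D_k$, the smooth function $a_Q$ is supported in $3Q$ and satisfies $|\partial^\gamma a_Q|\le2^{k|\gamma|}$ and $\int x^\gamma a_Q=0$ for $|\gamma|\le m_0$. Then*
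$$\Big\|\sum_k\sum_{Q\in\mathcal D_k}2^{-sk}\lambda_Qa_Q\Big\|_{\dot A^{\alpha+s,p}_q}\le C_s\Big[\sum_{Q\in\mathcal D_k}|\lambda_Q|\mathbf 1_Q\Big]_{A,q}.$$
4. *If $M>d/\min(1,p,q)$, then*
$$\Big[\sum_{Q\in\mathcal D_k}|\lambda_Q|(1+2^k|\cdot-x_Q|)^{-M}\Big]_{A,q}\le C_M\Big[\sum_{Q\in\mathcal D_k}|\lambda_Q|\mathbf 1_Q\Big]_{A,q}.$$
5. *If $p<p_1<\infty$, then $\dot A^{\alpha+s,p}_q\hookrightarrow\dot B^{d/p_1+s,p_1}_{q_0}$, where $q_0=q$ if $A=B$ and $q_0=p$ if $A=F$.*
6. *A bounded sequence in $\dot A^{s,p}_q$ has a subsequence converging in $\mathcal Z'$. The quasi-norm is lower semicontinuous for this convergence.*

Items 1 and 2 follow from the maximal inequalities for band-limited functions [16, §§1.3–1.6]. Item 3 is the synthesis theorem for smooth atoms [10]. Item 4 follows from the Fefferman–Stein inequality (see the appendix of the second paper in [10]). For item 5, see [11]. Item 6 follows from weak-$*$ compactness, the pointwise convergence of each Littlewood–Paley piece, and Fatou's lemma.

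Items 1, 3 and 6 also hold for the inhomogeneous spaces. In that case the indices are nonnegative, $\Delta_0$ is replaced by $\mathrm{Id}-\sum_{j\ge1}\Delta_j$, and $\mathcal Z'$ is replaced by $\mathcal S'$.

## 3. The approximation of $f$

Fix $0<p<\infty$ and put
$$r=\max(1,p),\qquad\theta=\alpha/2,\qquad L=(d+1)/p,\qquad W(x)=(1+|x|)^{-L}.$$
Let $J$ be a finite interval of integers. Let $f_j:\mathbb R^d\to V$ be $C^1$ functions with $f_j=0$ for $j\notin J$, and define $c_Q,c_j$ by (2.1). Let $N\in(0,\infty)$ be any number such that
$$\Big(\sum_{Q\in\mathcal D_j}c_Q^p\Big)^{1/p}\le N\qquad\text{for all }j.$$
The left-hand side equals $2^{\alpha j}\|c_j\|_{L^p}$, so it is at most $[c_j]_{A,q}$.

We first retain the dominant frequencies:
$$h_j(x)=\begin{cases}c_j(x)&\text{if }2^{\theta j}c_j(x)\ge2^{\theta i}c_i(x)\text{ for all }i<j,\\0&\text{otherwise.}\end{cases}\tag{3.1}$$
The function $h_j$ takes a constant value $h_Q$ on each $Q\in\mathcal D_j$.

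The construction depends on one large parameter $\Lambda\ge2\sqrt d$. Lemma 4.3 will fix a number $\tau=\tau(d,p,\Lambda)\in(0,1/\Lambda]$, and we set $\eta=\tau^2$. For $k\in\mathbb Z$ and $j\ge k$, define
$$\omega_{k,j}(x)=\Big(\sum_{Q\in\mathcal D_j}\big[h_QW(2^k(x-x_Q))\big]^r\Big)^{1/r},\qquad\omega_k=\eta\sum_{j\ge k}(1-\eta)^{j-k}\omega_{k,j}.\tag{3.2}$$
The set of *flat points* at scale $k$ is
$$E_k=\big\{x:\ \omega_k(x)>0,\ \ |\omega_{k+n}(x)-\omega_k(x)|\le\tau2^{\theta|n|}\omega_k(x)\ \text{ for all }n\in\mathbb Z\big\}.\tag{3.3}$$
For $k\in J$, let $Z_k$ be a maximal subset of $E_k$ whose points are at mutual distance at least $2^{-k}$. For $k\notin J$, let $Z_k=\emptyset$. With $Q_k(z)$ denoting the cube of $\mathcal D_k$ that contains $z$, put
$$\rho_k=\sum_{z\in Z_k}\omega_k(z)\mathbf 1_{Q_k(z)},\qquad t_k=\Big(\sum_{z\in Z_k}\omega_k(z)^p\Big)^{1/p}.$$

The existence results all rest on the next two propositions.

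**Proposition 3.1.** *There is $K=K(d,p)$ with the following property. Let $\Psi\in\mathcal S(\mathbb R^d;\operatorname{End}V)$ satisfy $\Psi(0)=\mathrm{Id}$, and let $\Lambda\ge\Lambda_0(d,p,\Psi)$. Then there are vectors $\lambda_{k,z}\in V$ with $|\lambda_{k,z}|\le K\omega_k(z)$ such that*
$$F=\sum_jf_j-\sum_k\sum_{z\in Z_k}\Psi(2^k(\cdot-z))\lambda_{k,z}\tag{3.4}$$
*satisfies $\|F\|_{L^\infty}\le C(d,p,\Psi,\Lambda)\,N$.*

**Proposition 3.2.** *For $0<q\le\infty$,*
$$[\rho_k]_{B,q}=\|t_k\|_{\ell^q}\le C[c_j]_{B,q},\tag{3.5}$$
$$[\rho_k]_{F,q}+\|t_k\|_{\ell^p}\le C[c_j]_{F,\infty},\tag{3.6}$$
*where $C=C(d,p,q,\Lambda)$. The constant is independent of $\Lambda$ in (3.5) if $p,q\ge1$, and in (3.6) if $p\ge1$.*

## 4. Properties of $\omega_k$

Implicit constants in this section do not depend on $\Lambda$ or $\tau$.

### 4.1. Pointwise estimates

The weight $W$ is radially decreasing and satisfies $W\le1$ and $W(y)\le(1+|x-y|)^LW(x)$. Since $r\ge p$, definition (3.2) gives
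$$0\le\omega_k\le N,\qquad(1-\eta)\omega_{k+1}\le\omega_k,\tag{4.1}$$
$$\omega_k(y)\le(1+2^k|x-y|)^L\omega_k(x).\tag{4.2}$$

The $\omega_k$ majorize the $c_k$ after summation over scales.

**Lemma 4.1.** *There is $C_0=C_0(d,p)$ such that, for every finite interval $I\subset\mathbb Z$,*
$$\sum_{k\in I}c_k\le C_0\sum_{k\in I}\omega_k+C_0N/\eta.$$

*Proof.* Let $I=[\![a,b]\!]$. If $i$ maximizes $2^{\theta i}c_i(x)$ among $i\le j$, then $h_i(x)=c_i(x)$. Hence $c_j\le\sum_{i\le j}2^{-\theta(j-i)}h_i$. Summing over $j\in I$ and using $h_i\le N$ for $i<a$, we get
$$\sum_{j\in I}c_j\lesssim\sum_{j\in I}h_j+N.$$
Keeping only the cube that contains $x$ in (3.2) shows that $\omega_{k,j}(x)\gtrsim h_j(x)$ for $k\le j$. Therefore
$$\sum_{k\in I}\omega_k\gtrsim\sum_{j\in I}\big(1-(1-\eta)^{j-a+1}\big)h_j\ge\sum_{j\in I}h_j-N/\eta.\qquad\square$$

The scales that are not flat carry a small part of this sum.

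**Lemma 4.2.** *For every finite interval $I\subset\mathbb Z$,*
$$\sum_{k\in I}\omega_k\mathbf 1_{\mathbb R^d\setminus E_k}\lesssim\tau\sum_{k\in I}\omega_k+N/\tau.$$

*Proof.* By (4.1), $\omega_{k+1}-\omega_k\le\eta\omega_{k+1}$. Since $|t|=2t_+-t$, this yields
$$|\omega_{k+1}-\omega_k|\le2\eta\omega_{k+1}+\omega_k-\omega_{k+1}.$$
We sum over a translate of $I$. The last two terms telescope and $2\eta\le1$, so
$$\sum_{k\in I}|\omega_{k+i+1}-\omega_{k+i}|\le2\eta\sum_{k\in I}\omega_k+(|i+1|+1)N\qquad(i\in\mathbb Z).$$
Adding $|n|$ of these inequalities gives
$$\sum_{k\in I}|\omega_{k+n}-\omega_k|\le2\eta|n|\sum_{k\in I}\omega_k+|n|(|n|+1)N.$$
Outside $E_k$ we have $\omega_k\le\tau^{-1}\sum_n2^{-\theta|n|}|\omega_{k+n}-\omega_k|$, by (3.3). Summing this over $k\in I$ and using $\eta=\tau^2$ completes the proof. $\square$

We now come to the main geometric fact.

**Lemma 4.3.** *One can choose $\tau=\tau(d,p,\Lambda)\in(0,1/\Lambda]$ so that the following holds. If $x\in E_k$, $y\in E_i$ and $|k-i|\le\Lambda$, then*
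$$2^k|x-y|<1/\Lambda\qquad\text{or}\qquad2^k|x-y|>\Lambda.$$

*Proof.* Suppose that $1/\Lambda\le2^k|x-y|\le\Lambda$. For an integer $n\ge1$, a point $u\in\mathbb R^d$ and $v\in\{x,y\}$, write $W_\pm(v)=W(2^{k\pm n}(v-u))$. For both values of $v$,
$$W_+(v)\le W_-(v)\le(1+2^{-n}\Lambda)^L\min\big(W_-(x),W_-(y)\big).$$
For at least one value of $v$, the number $t=2^k|v-u|$ is at least $1/(2\Lambda)$, and then
$$\frac{W_+(v)}{W_-(v)}=\Big(\frac{1+2^{-n}t}{1+2^nt}\Big)^L\le(3\Lambda2^{-n})^L.$$
We can therefore fix $n=n(d,p,\Lambda)$ such that, for every $u$,
$$W_+(x)^r+W_+(y)^r\le\tfrac32\min\big(W_-(x),W_-(y)\big)^r.$$
Take $u=x_Q$, multiply by $h_Q^r$ and sum over $Q\in\mathcal D_j$. For $j\ge k+n$ and both values of $v$, we obtain
$$\big(\omega_{k+n,j}(x)^r+\omega_{k+n,j}(y)^r\big)^{1/r}\le(3/2)^{1/r}\omega_{k-n,j}(v).$$
Now multiply by $\eta(1-\eta)^{j-k-n}$ and sum over $j\ge k+n$. The triangle inequality in $\ell^r$ gives
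$$\big(\omega_{k+n}(x)^r+\omega_{k+n}(y)^r\big)^{1/r}\le(3/2)^{1/r}(1-\eta)^{-2n}\omega_{k-n}(v).$$
Choosing for $v$ the point at which $\omega_{k+n}$ is smaller, we find
$$(4/3)^{1/r}(1-\tau^2)^{2n}\,\omega_{k+n}(v)\le\omega_{k-n}(v).$$

On the other hand, let $\tau'=\tau2^{\theta(n+\Lambda)}$. If $\tau'<1$, the flatness of $v$, at scale $k$ or $i$, implies
$$\omega_{k+n}(v)>0,\qquad\omega_{k-n}(v)\le\frac{1+\tau'}{1-\tau'}\,\omega_{k+n}(v).$$
Since $n$ does not depend on $\tau$, the last two displays are incompatible when $\tau$ is small enough. $\square$

Applying the lemma with $i=k\in J$, and using the maximality of $Z_k$, we get
$$|z-z'|>\Lambda2^{-k}\ \text{ for distinct }z,z'\in Z_k,\qquad\operatorname{dist}(x,Z_k)<2^{-k}/\Lambda\ \text{ for }x\in E_k.\tag{4.3}$$
In particular, the cubes $Q_k(z)$, $z\in Z_k$, are distinct.

We record one more consequence of flatness. If $z\in Z_k$ and $i\le k$, then $\omega_i(z)\le2\cdot2^{\theta(k-i)}\omega_k(z)$. By (4.2) and $\alpha=2\theta$, it follows that for every $y\in\mathbb R^d$,
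$$2^{\alpha i}\omega_i(y)\le2(1+2^i|y-z|)^L\,2^{-\theta(k-i)}\,2^{\alpha k}\omega_k(z).\tag{4.4}$$

### 4.2. Integral estimates

*Proof of Proposition 3.2.* The cubes $Q_k(z)$ are distinct, so $2^{\alpha k}\|\rho_k\|_{L^p}=t_k$. Put $a_j=(\sum_{Q\in\mathcal D_j}h_Q^p)^{1/p}=2^{\alpha j}\|h_j\|_{L^p}$. Since $p\le r$, $Lp>d$ and $Z_k$ is $2^{-k}$-separated,
$$\sum_{z\in Z_k}\omega_{k,j}(z)^p\le\sum_{Q\in\mathcal D_j}h_Q^p\sum_{z\in Z_k}W(2^k(z-x_Q))^p\lesssim a_j^p.$$
With $\nu=\min(1,p,q)$, the $\nu$-triangle inequality in $\ell^q(\ell^p)$ gives
$$\|t_k\|_{\ell^q}^\nu\lesssim\Big(\sum_{n\ge0}\big(\eta(1-\eta)^n\big)^\nu\Big)\|a_j\|_{\ell^q}^\nu.\tag{4.5}$$
The series converges, and it equals $1$ when $\nu=1$. As $h_j\le c_j$, this proves (3.5).

Next fix $x$, and let $j$ be the largest index with $h_j(x)>0$, if there is one. By (3.1), $2^{\alpha i}h_i(x)\le2^{-\theta(j-i)}2^{\alpha j}c_j(x)$ for $i\le j$. Hence
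$$\sum_i(2^{\alpha i}h_i)^p\lesssim\sup_j(2^{\alpha j}c_j)^p,$$
and integration gives $\|a_j\|_{\ell^p}\lesssim[c_j]_{F,\infty}$. Together with (4.5) for $q=p$, this is the bound on $\|t_k\|_{\ell^p}$ in (3.6).

Finally, let $k$ be the largest index with $\rho_k(x)>0$, if there is one, and let $x\in Q_k(z)$ with $z\in Z_k$. If $i\le k$ and $x\in Q_i(y)$, then $2^i|y-z|\le\sqrt d$. So (4.4) gives $2^{\alpha i}\rho_i(x)\lesssim2^{-\theta(k-i)}2^{\alpha k}\rho_k(x)$. Thus
$$\|2^{\alpha i}\rho_i(x)\|_{\ell^q(i)}\lesssim2^{\alpha k}\rho_k(x)\le\|2^{\alpha i}\rho_i(x)\|_{\ell^p(i)},$$
and $[\rho_k]_{F,q}\lesssim\|t_k\|_{\ell^p}$. $\square$

## 5. Estimating $F$

*Proof of Proposition 3.1.* Set $K=2C_0+4$, with $C_0$ as in Lemma 4.1. We denote by $C_\Psi$ constants that depend only on $d,p,\Psi$.

Multiplying all the $f_j$ by a positive number multiplies the $\omega_k$ by that number and leaves the sets $E_k$ unchanged. We may thus assume $N=\varepsilon$, where $\varepsilon=\varepsilon(d,p,\Psi,\Lambda)\le1/\Lambda$ will be chosen below.

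Let $F_k=0$ for $k<\min J$. For $k\in J$, define
$$\lambda_{k,z}=\omega_k(z)F_{k-1}(z),\qquad F_k=F_{k-1}+f_k-\sum_{z\in Z_k}\Psi(2^k(\cdot-z))\lambda_{k,z}.\tag{5.1}$$
We prove by induction that $|F_k|\le K$. This gives $|\lambda_{k,z}|\le K\omega_k(z)$ and $\|F\|_{L^\infty}\le(K/\varepsilon)N$. Both inequalities are invariant under the normalization.

**Step 1: the damping matrix.** By (4.2), the separation of $Z_i$ and the decay of $\Psi$,
$$\sum_{z\in Z_i}\omega_i(z)\,(1+2^i|x-z|)\,\big(|\Psi|+|\nabla\Psi|\big)(2^i(x-z))\le C_\Psi\omega_i(x).\tag{5.2}$$
Let $H_i(x)=\sum_{z\in Z_i}\omega_i(z)\Psi(2^i(x-z))$. We claim that, for $i\in J$,
$$|H_i-\omega_i\,\mathrm{Id}|\le C_\Psi\big(\Lambda^{-1}+\mathbf 1_{\mathbb R^d\setminus E_i}\big)\omega_i.\tag{5.3}$$
Outside $E_i$, this follows from (5.2). If $x\in E_i$, then (4.3) provides $z\in Z_i$ with $2^i|x-z|<1/\Lambda$. By (4.2) and $\Psi(0)=\mathrm{Id}$, the corresponding term of $H_i(x)$ differs from $\omega_i(x)\mathrm{Id}$ by at most $C_\Psi\Lambda^{-1}\omega_i(x)$. All other points $z'\in Z_i$ satisfy $2^i|x-z'|\ge\Lambda/2$. By (5.2), they contribute at most $C_\Psi\Lambda^{-1}\omega_i(x)$ in total.

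**Step 2: one step of the recursion.** Let $k\in J$, and assume that $|F_i|\le K$ for all $i<k$. For $i\le k$, (5.1) and (5.2) give
$$|F_i-F_{i-1}|+2^{-i}|\nabla(F_i-F_{i-1})|\le C_\Psi N,\qquad\text{hence}\quad|\nabla F_i|\le C_\Psi N2^i.\tag{5.4}$$
We replace $F_{i-1}(z)$ by $F_{i-1}(x)$ in (5.1) and estimate the error by (5.2) and (5.4):
$$\big|F_i(x)-(\mathrm{Id}-H_i(x))F_{i-1}(x)-f_i(x)\big|\le C_\Psi N\omega_i(x).$$
Since $\omega_i\le N\le1/\Lambda$, it follows from (5.3) that, for $i\in J$ with $i\le k$,
$$|F_i|\le(1-\omega_i)|F_{i-1}|+c_i+C_\Psi\big(\Lambda^{-1}+\mathbf 1_{\mathbb R^d\setminus E_i}\big)\omega_i.\tag{5.5}$$

**Step 3: summation over scales.** Suppose that $|F_k(x)|>K$ for some $x$. Let $a<k$ be the largest index with $|F_a(x)|\le K/2$, and let $I=[\![a+2,k]\!]\subset J$, which may be empty. By (5.4), $|F_{a+1}(x)|\le K/2+C_\Psi N$. Moreover $|F_{i-1}(x)|>K/2$ for every $i\in I$.

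We sum (5.5) over $I$ and apply Lemmas 4.1 and 4.2, recalling that $\eta\le\tau\le1/\Lambda$. This gives
$$|F_k(x)|\le\frac K2+\Big(C_0-\frac K2+\frac{C_\Psi}\Lambda\Big)\sum_{i\in I}\omega_i(x)+\frac{C_\Psi\varepsilon}\eta.$$
Since $C_0-K/2=-2$, the coefficient of the sum is negative for $\Lambda\ge\Lambda_0:=C_\Psi$. Choose $\varepsilon$ so that the last term is at most $1$. Then $|F_k(x)|\le K/2+1\le K$, a contradiction. $\square$

The argument is pointwise, so it can be localized.

**Proposition 5.1.** *In the setting of Proposition 3.1, let $\Omega$ be a bounded open set. Suppose that $\Psi\in C_c^\infty(B_1)$ and that the partial sums $S_k=\sum_{j\le k}f_j$ satisfy $|S_k|\le N$ on $\partial\Omega$. Then the conclusion holds with $L^\infty(\Omega)$ in place of $L^\infty$, and with $\lambda_{k,z}=0$ unless $B(z,2^{1-k})\subset\Omega$.*

*Proof.* In (5.1), retain only the centers with $B(z,2^{1-k})\subset\Omega$. The induction hypothesis is now $|F_i|\le K$ on $\Omega$ for $i<k$. The retained centers lie in $\Omega$, so (5.4) still holds on $\mathbb R^d$.

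Let $x\in\Omega$, and let $b\in\mathbb Z$ satisfy $2^{-b-1}<\operatorname{dist}(x,\partial\Omega)\le2^{-b}$. Every retained term of scale $i\le b$ vanishes at $x$. As $|\nabla S_i|\le2^{i+1}N$, we get $|F_i(x)|=|S_i(x)|\le3N$ for $i\le\min(k,b)$. By (5.4), if $\varepsilon$ is small, then $|F_i(x)|\le K/2$ for all $i\le\min(k,b+2)$.

Hence, if $|F_k(x)|>K$, the index $a$ in Step 3 is at least $b+2$. For $i\ge b+3$, every $z\in Z_i$ with $|x-z|<2^{-i}$ is retained. Therefore (5.5) holds at $x$ for all $i\in I$, and Step 3 applies unchanged. $\square$

## 6. Estimating $f-F$

In this section $V=\mathbb R$, the exponents $p,q$ are as in Theorem 1.1, and $\kappa\le mp$, $\kappa<d$. Let $\sigma\ge2p$ be an integer, and put
$$\beta=\frac\kappa p+\frac1\sigma,\qquad M=\alpha+1+\frac d{\min(1,q)},\qquad\Phi(x)=(1+|x'|)^{-\beta}(1+|x''|)^{-M}.$$
Then
$$\frac1p\le\beta\le\alpha-\frac1{2p},\qquad\|\Phi\|_{L^p}\lesssim\sigma^{1/p}.\tag{6.1}$$
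Implicit constants below are independent of $\sigma$, $\Lambda$ and the radius $R$. Note that the constants in Proposition 3.2 are independent of $\Lambda$ for the present exponents.

Our profile is a logarithmic cut-off in the variable $x'$.

**Lemma 6.1.** *There is a real Schwartz function $\Psi$ with spectrum in $\{1\le|\xi|\le2\}$ such that $\Psi(0)=1$ and $|\partial_{x'}^\gamma\Psi|\lesssim\sigma^{-1}\Phi$ for $|\gamma|=m$.*

*Proof.* Fix real functions $\chi_1\in\mathcal S(\mathbb R^\kappa)$ and $\chi_2\in\mathcal S(\mathbb R^{d-\kappa})$, both equal to $1$ at the origin, with spectra in $\{|\xi'|\le1/2\}$ and $\{1\le|\xi''|\le3/2\}$ respectively. Set
$$\Psi(x)=\frac1\sigma\sum_{i=0}^{\sigma-1}\chi_1(2^{-i}x')\chi_2(x'').$$
For $0\le i<\sigma$ we have $2^{-im}\le2^{-i\kappa/p}\le2\cdot2^{-i\beta}$. Hence
$$|\partial_{x'}^\gamma\Psi(x)|\lesssim\frac1\sigma(1+|x''|)^{-M}\sum_{i\ge0}2^{-i\beta}(1+2^{-i}|x'|)^{-\alpha-1}.$$
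Splitting the sum where $2^i\simeq1+|x'|$ bounds it by $C(1+|x'|)^{-\beta}$, uniformly for $1/p\le\beta\le\alpha$. $\square$

**Lemma 6.2.** *Let $R\ge1$ and $G_k=\sum_{z\in Z_k}\omega_k(z)\,(\Phi\mathbf 1_{B_R})(2^k(\cdot-z))$. If $\Lambda$ is large enough in terms of $d,p,R$, then*
$$[G_k]_{A,q}\lesssim\sigma^{1/p}[c_j]_{A,q}.$$

*Proof.* Choose an integer $n\ge1$ with $(1+2R)^L2^{-\theta n}\le R^{-\alpha}$, and assume $\Lambda\ge\max(2^{n+1}R,\,2^{\theta n+1})$. By (4.3), the balls $B(z,R2^{-k})$, $z\in Z_k$, are disjoint. Therefore
$$2^{\alpha k}\|G_k\|_{L^p}\le\|\Phi\|_{L^p}\,t_k.\tag{6.2}$$
When $A=B$, the lemma follows from (3.5) and (6.1).

When $A=F$, it suffices to prove the pointwise bound
$$\|2^{\alpha i}G_i\|_{\ell^q(i)}\lesssim\sup_i2^{\alpha i}G_i+R^{-\alpha}\sup_k\sup_{z\in Z_k}2^{\alpha k}\omega_k(z)\mathbf 1_{B(z,R2^{-k})}.\tag{6.3}$$
Indeed, bound each supremum by an $\ell^p$ sum. By (6.2) and $\alpha p=d$, the right-hand side then has $L^p$ norm $\lesssim(\|\Phi\|_{L^p}+1)\|t_k\|_{\ell^p}$, and (3.6) applies.

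Fix $x$ such that $\mathcal I=\{i:G_i(x)\neq0\}$ is nonempty. For $i\in\mathcal I$, let $z_i$ be the point of $Z_i$ with $|x-z_i|<R2^{-i}$. Let $k=\max\mathcal I$. Then $2^i|z_i-z_k|<2R$ for all $i\in\mathcal I$.

*The indices $i<k-n$.* By (4.4),
$$2^{\alpha i}G_i(x)\le2(1+2R)^L2^{-\theta(k-i)}2^{\alpha k}\omega_k(z_k).$$
By the choice of $n$, the $\ell^q$ sum of these terms is controlled by the last term of (6.3).

*The indices $i\in\mathcal I$ with $i\ge k-n$.* Here $k-i\le\Lambda$ and $2^k|z_i-z_k|<2^{n+1}R\le\Lambda$. Lemma 4.3 therefore gives $2^k|z_i-z_k|<1$. Since $\tau2^{\theta n}\le1/2$, (4.2) and the flatness of $z_k$ show that $\omega_i(z_i)\simeq\omega_i(z_k)\simeq\omega_k(z_k)$. With $y=x-z_k$, we thus have
$$2^{\alpha i}G_i(x)\simeq\omega_k(z_k)\,\Theta_i,\qquad\Theta_i=2^{\alpha i}\Phi(2^iy).$$
For $i\le j$, the definition of $\Phi$ yields
$$\Theta_i\le2^M2^{-(\alpha-\beta)(j-i)}\Theta_j\quad\text{if }2^j|y''|\le1,$$
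$$\Theta_j\le2^M2^{-(M-\alpha)(j-i)}\Theta_i\quad\text{if }2^i|y''|>1.$$
Recall that $\alpha-\beta\ge1/(2p)$ and $M-\alpha\ge1$. On any finite set of indices, the $\ell^q$ quasi-norm of $(\Theta_i)$ is therefore at most a fixed multiple of its maximum on that set. So these indices are controlled by the first term on the right of (6.3). $\square$

**Proposition 6.3.** *Let $\Psi$ be as in Lemma 6.1, let $\Lambda$ be large enough in terms of $\sigma$, and let $F$ be given by Proposition 3.1. Then $w=\sum_jf_j-F$ satisfies*
$$\sum_{|\gamma|=m}\|\partial_{x'}^\gamma w\|_{\dot A^{\alpha-m,p}_q}\lesssim\sigma^{-1+1/p}[c_j]_{A,q},\qquad\|w\|_{\dot A^{\alpha,p}_q}\le C_\sigma[c_j]_{A,q}.$$

*Proof.* Since $\Psi$ is a Schwartz function, there is $R=R(\sigma)\ge1$ such that $|\partial_{x'}^\gamma\Psi(x)|\le\sigma^{-1}(1+|x|)^{-M}$ for $|x|\ge R$ and $|\gamma|=m$. Take $\Lambda$ large enough for Proposition 3.1 and Lemma 6.2.

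Write $w=\sum_kw_k$, where $w_k=\sum_{z\in Z_k}\lambda_{k,z}\Psi(2^k(\cdot-z))$. Because $K$ does not depend on $\Psi$,
$$2^{-mk}|\partial_{x'}^\gamma w_k|\lesssim\frac1\sigma\,G_k+\frac1\sigma\sum_{z\in Z_k}\omega_k(z)(1+2^k|\cdot-z|)^{-M}.$$
Items 2 and 4 of Proposition 2.1 give
$$\|\partial_{x'}^\gamma w\|_{\dot A^{\alpha-m,p}_q}\lesssim\sigma^{-1}\big([G_k]_{A,q}+[\rho_k]_{A,q}\big).$$
The first estimate now follows from Lemma 6.2 and Proposition 3.2. The second follows in the same way from $|\Psi(x)|\le C_\sigma(1+|x|)^{-M}$. $\square$

## 7. Completion of the proof of Theorem 1.1

### 7.1. Sufficiency

Assume (ii). Treating real and imaginary parts separately, we may take $f$ real. Since $p>1$, the factor $\sigma^{-1+1/p}$ tends to $0$ as $\sigma\to\infty$. Given $\delta$, we fix $\sigma$ large enough and then fix $\Lambda$ as in Proposition 6.3.

Apply the construction to $f_j=\Delta_jf$, $j\in J=[\![-n,n]\!]$. By Propositions 2.1(1), 3.1 and 6.3, we obtain $\sum_{|j|\le n}\Delta_jf=F^{(n)}+w^{(n)}$ with
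$$\sum_{|\gamma|=m}\|\partial_{x'}^\gamma w^{(n)}\|_{\dot A^{\alpha-m,p}_q}\le\delta\|f\|_{\dot A^{\alpha,p}_q},\qquad\|F^{(n)}\|_{L^\infty}+\|w^{(n)}\|_{\dot A^{\alpha,p}_q}\le C_\delta\|f\|_{\dot A^{\alpha,p}_q},$$
uniformly in $n$. Along a subsequence, $F^{(n)}$ converges weakly-$*$ in $L^\infty$ to some $F$. Then $w^{(n)}\to f-F$ in $\mathcal Z'$, and Proposition 2.1(6) gives (i).

### 7.2. Necessity

Assume that $\kappa=d$ or $\kappa>mp$. Choose $p_1\in(p,\infty)$, with $mp_1<\kappa$ if $\kappa<d$. We claim that every $v\in L^{p_1}$ with spectrum in $\{1/2\le|\xi|\le2\}$ satisfies
$$\|v\|_{L^\infty}\lesssim\sum_{|\gamma|=m}\|\partial_{x'}^\gamma v\|_{L^{p_1}}.\tag{7.1}$$

If $\kappa=d$, then $v=\sum_{|\gamma|=m}k_\gamma*\partial^\gamma v$ for fixed Schwartz functions $k_\gamma$, and (7.1) follows from Hölder's inequality. If $\kappa<d$, note that $v\in W^{m,p_1}(\mathbb R^d)$, and let $1/p_2=1/p_1-m/\kappa$. The Sobolev inequality in $\mathbb R^\kappa$, applied for almost every $x''$, bounds $\|v\|_{L^{p_1}_{x''}L^{p_2}_{x'}}$ by the right-hand side of (7.1). Moreover $v$ equals its convolution with a fixed Schwartz function. Hölder's inequality for mixed norms then gives (7.1).

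Let $q_0>1$ be as in Proposition 2.1(5). Rescaling (7.1) and using that embedding, we obtain, for every $g\in\dot A^{\alpha,p}_q$,
$$\big\|\,\|\Delta_jg\|_{L^\infty}\big\|_{\ell^{q_0}(j)}\lesssim\sum_{|\gamma|=m}\|\partial_{x'}^\gamma g\|_{\dot B^{d/p_1-m,p_1}_{q_0}}\lesssim\sum_{|\gamma|=m}\|\partial_{x'}^\gamma g\|_{\dot A^{\alpha-m,p}_q}.\tag{7.2}$$

Fix $\chi\in\mathcal S$ with $\chi(0)=1$ and spectrum in $\{1/2\le|\xi|\le2\}$. Let $f=\sum_{j=1}^n\chi(2^j\cdot)$. Then
$$f(0)=n,\qquad\|f\|_{\dot A^{\alpha,p}_q}\lesssim n^{1/q_0}.$$
The norm bound follows from Proposition 2.1(2). For $A=F$, one also uses
$$\|2^{\alpha j}\chi(2^jx)\|_{\ell^q(1\le j\le n)}\lesssim\min\big(2^{\alpha n},|x|^{-\alpha},|x|^{-\alpha-1}\big).$$

The operator $\Pi=\sum_{j=0}^{n+1}\Delta_j$ fixes $f$. Its kernel is a difference of two $L^1$-normalized dilates of one Schwartz function, so $\Pi$ is bounded on $L^\infty$ uniformly in $n$. If $F$ is as in (i), Hölder's inequality and (7.2) give
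$$n\le|\Pi F(0)|+\sum_{j=0}^{n+1}\|\Delta_j(f-F)\|_{L^\infty}\le CC_\delta\,n^{1/q_0}+C\delta\,n,$$
with $C$ independent of $\delta$ and $n$. This is false when $C\delta<1$ and $n$ is large. $\square$

## 8. Solving Hodge systems

*Proof of Theorem 1.2.* By (1.1), the ranges of the maps $P_\gamma$ span $V$. As in [17], we can therefore choose linear maps $T_\gamma:V\to U$ with $\sum_{|\gamma|=m}P_\gamma T_\gamma=\mathrm{Id}$.

Let $m_0$ be given by Proposition 2.1(3) with $s=m$. Take $\zeta\in C_c^\infty(B_1)$ that equals $1$ near $0$ and has vanishing moments up to order $m_0+m$. Such a function is obtained from any cut-off by subtracting a function that is supported in an annulus and has the same moments. Set
$$\Xi(x)=\zeta(x)\sum_{|\gamma|=m}\frac{x^\gamma}{\gamma!}T_\gamma,\qquad\Psi=P(D)\Xi.$$
Then $\Psi=\mathrm{Id}$ near $0$, and $\Xi$ has vanishing moments up to order $m_0$.

Fix $\Lambda$ admissible for $\Psi$, and apply Proposition 3.1 to $f_j=\Delta_jf$, $|j|\le n$. Define
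$$u^{(n)}=\sum_k\sum_{z\in Z_k}2^{-mk}\,\Xi(2^k(\cdot-z))\lambda_{k,z}.\tag{8.1}$$
By (3.4), the function $F^{(n)}=\sum_{|j|\le n}\Delta_jf-P(D)u^{(n)}$ satisfies $\|F^{(n)}\|_{L^\infty}\lesssim\|f\|_{\dot A^{\alpha,p}_q}$. The entries of $\Xi(2^k(\cdot-z))$ are fixed multiples of atoms for the cube $Q_k(z)$, and these cubes are distinct. Propositions 2.1 and 3.2 thus give
$$\|u^{(n)}\|_{\dot A^{\alpha+m,p}_q}\lesssim[\rho_k]_{A,q}\lesssim\|f\|_{\dot A^{\alpha,p}_q}.$$

Along a subsequence, $F^{(n)}\to F$ weakly-$*$ in $L^\infty$ and $u^{(n)}\to u$ in $\mathcal Z'$. The limits obey the same bounds, and $f=F+P(D)u$. This identity also gives the bound on $\|F\|_{\dot A^{\alpha,p}_q}$.

It remains to prove continuity. If only finitely many $\Delta_jf$ are nonzero, no limit is needed. In that case $F$ is continuous and vanishes at infinity, because the sequences $(c_Q)_{Q\in\mathcal D_j}$ and $(\lambda_{k,z})_{z\in Z_k}$ belong to $\ell^p$. When $q<\infty$, such distributions are dense. Any $f$ is then a sum $\sum_{i\ge0}g_i$ of such distributions with $\|g_i\|_{\dot A^{\alpha,p}_q}\lesssim2^{-i}\|f\|_{\dot A^{\alpha,p}_q}$. We decompose each $g_i$ and add the results. The series of bounded parts converges uniformly. $\square$

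*Proof of Corollary 1.3.* Let $P(D)=\mathrm d$, acting on $(l-1)$-forms. Condition (1.1) holds because the forms $\xi\wedge e$ span $\Lambda^l\mathbb R^d$. Set $f=\mathrm d^*|D|^{-2}\mathrm d\varphi$, so that $\mathrm df=\mathrm d\varphi$. The operator $\mathrm d^*|D|^{-2}$ is a Fourier multiplier that is smooth away from $0$ and homogeneous of degree $-1$. Hence $\|f\|_{\dot A^{\alpha,p}_q}\lesssim\|\mathrm d\varphi\|_{\dot A^{\alpha-1,p}_q}$ by [16, §5.2]. Write $f=F+\mathrm du$ by Theorem 1.2, and take $\psi=F$. $\square$

*Proof of Theorem 1.4.* Let $f=\sum_{j\ge0}f_j$ be the inhomogeneous Littlewood–Paley decomposition, and write $\|f\|$ for $\|f\|_{A^{\alpha,p}_q}$. The surface measure $\mu$ of $\partial\Omega$ satisfies $\mu(B(y,t))\simeq t^{d-1}$ for $y\in\partial\Omega$ and $0<t\le1$. Hence
$$\|f_j\|_{L^r(\mu)}\le\Big(\sum_{Q\in\mathcal D_j}c_Q^r\,\mu(Q)\Big)^{1/r}\lesssim2^{-j(d-1)/r}\|f\|.\tag{8.2}$$
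The trace is $\operatorname{tr}f=\sum_jf_j|_{\partial\Omega}$, and by (8.2) this series converges in $L^r(\mu)$.

Let $S_k=\sum_{j\le k}f_j$ for $k\ge0$, and let $y\in\partial\Omega$. Since $|\nabla S_k|\lesssim2^k\|f\|$, the value $S_k(y)$ differs from the $\mu$-average of $S_k$ over $B(y,2^{-k})$ by at most $C\|f\|$. On $\partial\Omega$ we have $S_k=\operatorname{tr}f-\sum_{j>k}f_j$. So (8.2) and Hölder's inequality give
$$|S_k(y)|\lesssim\|\operatorname{tr}f\|_{L^\infty}+\|f\|\sum_{j\ge k}2^{-(j-k)(d-1)/r}\lesssim\|\operatorname{tr}f\|_{L^\infty}+\|f\|.$$

We can therefore apply Proposition 5.1 with $J=[\![0,n]\!]$, with $\Psi=P(D)\Xi$ as above, and with $N\simeq\|f\|+\|\operatorname{tr}f\|_{L^\infty}$. Formula (8.1) defines $u^{(n)}\in C_c^\infty(\Omega)$ such that
$$\|u^{(n)}\|_{A^{\alpha+m,p}_q}\lesssim\|f\|,\qquad\|S_n-P(D)u^{(n)}\|_{L^\infty(\Omega)}\lesssim N.$$
A subsequence converges in $\mathcal S'$ to some $u$ supported in $\overline\Omega$, and both bounds pass to the limit.

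Finally, $P(D)u^{(n)}$ has zero trace. Each of its Littlewood–Paley pieces converges pointwise and boundedly to the corresponding piece of $P(D)u$. These pieces satisfy the bound (8.2) uniformly in $n$. Dominated convergence gives $\operatorname{tr}P(D)u=0$. $\square$

**Remark 8.1.** We note two further consequences.

(a) By (3.6), the proof of Theorem 1.2 decomposes every $f\in\dot F^{\alpha,p}_\infty$ as $F+P(D)u$ with
$$\|F\|_{L^\infty}+\|u\|_{\dot F^{\alpha+m,p}_q}\lesssim\|f\|_{\dot F^{\alpha,p}_\infty},$$
for any prescribed $q>0$. The correction can thus be taken in a smaller space than the datum.

(b) Let $\mathcal L(D)$ be a homogeneous operator of constant rank such that the kernels of $\mathcal L(\xi)$, $\xi\ne0$, span $V$. By Raiţă [13], there is a homogeneous operator $P(D)$ with $P(\xi)U=\ker\mathcal L(\xi)$ for all $\xi\neq0$. Theorem 1.2 then gives, for every $f\in\dot A^{\alpha,p}_q$, a solution $F\in\dot A^{\alpha,p}_q\cap L^\infty$ of $\mathcal L(D)F=\mathcal L(D)f$.

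**Remark 8.2.** Corollary 1.3 fails in $\dot B^{0,\infty}_q$ for $q>1$. Let $\varphi=g(x_d)\,\mathrm dx_1\wedge\dots\wedge\mathrm dx_l$, and suppose that $\mathrm d\psi=\mathrm d\varphi$ with $\psi$ bounded. Averaging over translations in $x_1,\dots,x_{d-1}$ and taking a weak-$*$ limit gives a bounded solution that depends only on $x_d$. Then $g$ is bounded modulo polynomials, which is false for a general $g\in\dot B^{0,\infty}_q(\mathbb R)$.
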